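\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{$L^p$--$L^q$ estimates for the elliptic maximal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elliptic maximal function is the supremum of the averages over all ellipses with a given center and semi-axes in $[1,2]$. Its optimal $L^p$ range is known, while the question of its $L^p$ improving property was left open by Lee, Lee, and Oh. We determine the range of $L^p$--$L^q$ boundedness up to the boundary. We do the same for axis-parallel ellipses, and for ellipsoids of arbitrary orientation in $\R^n$, $n\ge4$.
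\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and let $\sigma$ be the normalized surface measure on $\mathbb S^{n-1}$. For a positive definite symmetric matrix $A$ and a continuous function $f$, set
\[ f*\sigma_A(x)=\int_{\mathbb S^{n-1}}f(x-A^{-1/2}\omega)\,d\sigma(\omega). \]
The supremum over all multiples $A$ of the identity is the spherical maximal function, whose $L^p$ range was found by Stein \cite{St} and Bourgain \cite{B}. If the radius is confined to $[1,2]$, the operator also maps $L^p$ to $L^q$ for some $p<q$. In the plane Schlag \cite{Sc} showed that, apart from the boundary, the admissible $(1/p,1/q)$ form the triangle with vertices $(0,0)$, $(1/2,1/2)$, $(2/5,1/5)$. Higher dimensions and the endpoints are treated in \cite{SS,L,LZ}.

Less is known when the shape of the ellipsoid may vary. Let $\cK$ be the set of symmetric $n\times n$ matrices with eigenvalues in $[1/4,1]$, and put
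\[ \fM_nf(x)=\sup_{A\in\cK}|f*\sigma_A(x)|. \]
When $n=2$ we write $Mf$ for the supremum over the diagonal $A\in\cK$. The operator $\fM_2$ is the \emph{elliptic maximal operator} of Erdo\u gan \cite{E}. Lee, Lee, and Oh \cite{LLO} proved that $\fM_2$ and $M$ are bounded on $L^p$ for $p>12$ and $p>4$, respectively. The optimal ranges $p>4$ and $p>3$ are due to Zahl \cite{Z} and to Chen, Guo, and Yang \cite{CGY}, the latter using \cite{PYZ}. For axis-parallel ellipsoids in higher dimensions, the optimal $L^p$ range was obtained by Hickman and Zahl \cite{HZ} for $n=3$, and by Chen \cite{C} and J.\,B.~Lee, S.~Lee, and J.~Oh \cite{LLO2} for $n\ge4$. The last paper also contains $L^p$--$L^q$ bounds for coordinate dilations.

The question of an analogue of Schlag's theorem for $\fM_2$ was raised in \cite{LLO}, where it is noted that some estimates with $p<q$ hold. To our knowledge the optimal range has not been determined, either for $\fM_2$ or for $M$. Our first result gives both.

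\begin{thm}\label{thm-plane}
Let $\mathbf T$ and $\mathbf T'$ be the closed triangles with vertices
\[ (0,0),\ (\tfrac14,\tfrac14),\ (\tfrac29,\tfrac19)\qquad\text{and}\qquad (0,0),\ (\tfrac13,\tfrac13),\ (\tfrac27,\tfrac17), \]
respectively. The estimate $\|\fM_2f\|_q\lesssim\|f\|_p$ holds if $(1/p,1/q)$ is in the interior of $\mathbf T$, and fails if $(1/p,1/q)\notin\mathbf T$. The same is true for $M$ with $\mathbf T'$ in place of $\mathbf T$.
\end{thm}

In higher dimensions the region is no longer a triangle.

\begin{thm}\label{thm-high}
Let $n\ge4$ and let $\mathbf Q$ be the closed quadrilateral with vertices
\[ (0,0),\quad \Big(\frac12,\frac12\Big),\quad \Big(\frac12,\frac1{2n-2}\Big),\quad \Big(\frac n{2n+1},\frac1{2n+1}\Big). \]
The estimate $\|\fM_nf\|_q\lesssim\|f\|_p$ holds if $(1/p,1/q)$ is in the interior of $\mathbf Q$, and fails if $(1/p,1/q)\notin\mathbf Q$.
\end{thm}

We do not treat the boundaries of these regions, nor the case $n=3$.

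Our treatment of $M$ uses two devices from the work of J.~Lee and S.~Lee \cite{LL} on the circular maximal operator on Heisenberg radial functions. They use the square of a variable as a new coordinate, which turns a degenerate family of curves into a standard one. They then decompose dyadically around the set where their change of variables becomes singular. For $M$ we fix one coordinate of the center and square the corresponding variable, so that the ellipses become parabolas. (This substitution was applied to axis-parallel ellipsoids in \cite{C}.) The passage from the center and axes of an ellipse to its $3$-jet is singular at the vertices, so we decompose according to the distance from a vertex.

The standard estimate to which we reduce the planar problems is Zahl's theorem \cite{Z}, which extends Wolff's \cite{W}. As in \cite{CGY,Z}, it bounds the slices of a level set of the maximal function. We apply it a second time, to a family with one more parameter, to bound the projection of the level set. The product of the two bounds gives the off-diagonal vertex. For $M$, the gain in the first bound near a vertex of the ellipse exactly cancels the loss in the second.

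For Theorem \ref{thm-high} we use the coefficients of the equation of an ellipsoid as coordinates. The singular pairs of ellipsoids are then those whose pencil contains a form of rank one, and we decompose according to the distance from this set. The nearly singular pairs are counted by an argument of K\H ov\'ari--S\'os--Tur\'an type, a device brought into this subject by Kolasa and Wolff \cite{KW}.

The negative parts of both theorems follow from examples.

\smallskip
\noindent{\it Optimality of the ranges.}
The three regions are described by
\[ {\bf(a)}\ \frac1q\le\frac1p,\qquad {\bf(b)}\ \frac nq\ge\frac1p, \]
together with ${\bf(c)}$ for $\mathbf T$, ${\bf(c')}$ for $\mathbf T'$, and ${\bf(d)}$, ${\bf(e)}$ for $\mathbf Q$:
\[ {\bf(c)}\ 1+\frac1q\ge\frac5p,\quad {\bf(c')}\ 1+\frac1q\ge\frac4p,\quad {\bf(d)}\ p\ge2,\quad {\bf(e)}\ 1+\frac{n-1}q\ge\frac3p. \]
Condition ${\bf(a)}$ follows by testing on large balls.

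For the others, let $h_\alpha$ be quadratic polynomials depending linearly on $\alpha\in\R^n$, with $\alpha\mapsto\nabla h_\alpha(0)$ invertible. For $|\alpha|\le c$, with $c$ small, the equation $|y|^2+h_\alpha(y)=9/4$ defines an ellipsoid with semi-axes in $[1,2]$. Its center is a diffeomorphic function of $\alpha$. Suppose that $|h_\alpha|\lesssim\delta$ on a subset $\Gamma$ of the sphere $\{|y|=3/2\}$ for all $\alpha$ in a set $\mathcal P\subset\{|\alpha|\le c\}$. Let $F$ be the radial thickening of $\Gamma$ by $C\delta$. Each ellipsoid with $\alpha\in\mathcal P$ meets $F$ in a set of surface measure $\gtrsim|\Gamma|$. Hence the $L^p$--$L^q$ estimate implies
\[ |\Gamma|\,|\mathcal P|^{1/q}\lesssim(\delta|\Gamma|)^{1/p}. \]
We make the following choices and let $r\to0$.

For ${\bf(b)}$, $\Gamma$ is the whole sphere, $h_\alpha=\alpha\cdot y$, $|\alpha|\le r$, and $\delta=r$. For ${\bf(c)}$, $\Gamma$ is the arc of length $r$ centered at $(0,3/2)$, and
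\[ h_\alpha=\alpha_1y_1(y_2-\tfrac32)+\alpha_2(y_2-\tfrac32)^2,\qquad |\alpha_1|\le r,\qquad\delta=r^4. \]
For ${\bf(c')}$, $\Gamma$ is the arc of length $r$ centered at $(a,a)$, $a=3/\sqrt8$, and
\[ h_\alpha=\alpha_1(y_1-a)^2+\alpha_2(y_2-a)^2,\qquad |\alpha_1+\alpha_2|\le r,\qquad\delta=r^3. \]
The ellipses used for ${\bf(b)}$ and ${\bf(c')}$ are axis-parallel. For ${\bf(d)}$ and ${\bf(e)}$, $\Gamma$ is the zone $|y_1-1|\le r$. The choice $h_\alpha=(y_1-1)\,\alpha\cdot y$, $|\alpha|\le c$, $\delta=r$ gives ${\bf(d)}$. Finally, ${\bf(e)}$ follows from
\[ h_\alpha=\alpha_1(y_1-1)^2+(y_1-1)\sum_{i\ge2}\alpha_iy_i,\qquad |\alpha_2|,\dots,|\alpha_n|\le r,\qquad\delta=r^2. \]

\section{Proof of Theorems \ref{thm-plane} and \ref{thm-high}}
We deduce the theorems from Propositions \ref{prop-plane} and \ref{prop-high}, whose proofs occupy Sections \ref{sec-plane} and \ref{sec-high}.

\subsection{Thickened ellipsoids}
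For $0<\delta\le1/4$ let
\[ S^\delta(x,A)=\{y:\ |\langle A(y-x),y-x\rangle-1|\le\delta\}. \]
Given a measurable set $F\subset\R^n$ of finite measure and $\mu>0$, put
\[ E=\{x:\ |F\cap S^\delta(x,A)|\ge\mu\delta\ \text{ for some }A\in\cK\}. \]
Define $E'$ in the same way using only diagonal $A$. These sets are closed, and they are empty unless $\mu\lesssim1$. We write $X\lessapprox Y$ if $X\le C_\epsilon\delta^{-\epsilon}Y$ for every $\epsilon>0$.

\begin{prop}\label{prop-plane}
Let $n=2$. Then
\begin{align}
\mu^4|E|&\lessapprox|F|, & \mu^9|E|&\lessapprox|F|^2,\label{rot}\\
\mu^3|E'|&\lessapprox|F|, & \mu^7|E'|&\lessapprox|F|^2.\label{axis}
\end{align}
\end{prop}

\begin{prop}\label{prop-high}
Let $n\ge4$. Then
\[ \mu^2|E|\lessapprox|F|,\qquad \mu^{2n-2}|E|\lessapprox|F|^{n-1},\qquad\mu^{2n+1}|E|\lessapprox|F|^n. \]
\end{prop}

Each of these inequalities has the form $\mu^q|E|\lessapprox|F|^{q/p}$, where $(1/p,1/q)$ is a vertex of the corresponding region. Since $q/p\ge1$ and the shells have bounded diameter, it suffices to prove them for the part of $E$ in the ball $|x|\le1/10$. For this part they are trivial when $\delta\sim1$, because $\mu\lesssim\min(1,|F|/\delta)$. So we may assume that $\delta$ is small.

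\subsection{Decomposition}
Fix a smooth $\varphi\ge0$ supported in $[-1/8,1/8]$ with integral $1$, and let $\varphi_j(s)=2^j\varphi(2^js)$. Put $\psi_0=\varphi_0$ and $\psi_j=\varphi_j-\varphi_{j-1}$ for $j\ge1$. Define
\[ \cT_jf(x)=\sup_{A\in\cK}\Big|\int f(x-y)\,\psi_j(\langle Ay,y\rangle-1)\,|y|^{2-n}dy\Big|. \]
As $j\to\infty$, the measure $\varphi_j(\langle Ay,y\rangle-1)|y|^{2-n}dy$ converges weakly to a measure comparable to $\sigma_A$, uniformly in $A$. Thus, for continuous $f\ge0$,
\begin{equation}\label{sum}
\fM_nf\lesssim\sum_{j\ge0}\cT_jf.
\end{equation}

We use the following high frequency decay, which is a consequence of the local smoothing estimates of Lee, Lee, and Oh \cite[Section 2.2]{LLO}; see also \cite{CGY} and \cite[Section 1.3]{Z}. There are $p_*<\infty$ (any $p_*>12$ will do) and $c>0$ such that
\begin{equation}\label{llo}
\|\fM_2f\|_{p_*}\lesssim\lambda^{-c}\|f\|_{p_*}\qquad\text{if }\operatorname{supp}\widehat f\subset\{|\xi|\ge\lambda\},\ \lambda\ge1.
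\end{equation}

\begin{lem}\label{lem-decay}
For every $n\ge2$ there is $c>0$ such that $\|\cT_jf\|_{p_*}\lesssim2^{-cj}\|f\|_{p_*}$.
\end{lem}

\begin{proof}
Let $n=2$. In polar coordinates the integral defining $\cT_jf$ equals
\[ \pi(\det A)^{-1/2}\int\psi_j(s)\,f*\sigma_{A/(1+s)}(x)\,ds. \]
The case $j=0$ is clear, so let $j\ge1$ and $\lambda=2^{j/4}$. Write $f=f_1+f_2$, where $f_1$ is a smooth truncation of $f$ to frequencies $|\xi|\le2\lambda$ and $\widehat{f_2}$ vanishes for $|\xi|<\lambda$. For each fixed $s$, scaling and \eqref{llo} apply to $f_2$. Hence $\|\cT_jf_2\|_{p_*}\lesssim\lambda^{-c}\|f\|_{p_*}$. Since $\int\psi_j=0$, we also have
\[ \cT_jf_1(x)\lesssim2^{-j}\sup_{|y|\le3}|\nabla f_1(x-y)|\lesssim2^{-j}\lambda^3\int\frac{|f(z)|}{(1+|x-z|)^{3}}\,dz. \]
This proves the lemma in the plane.

For $n\ge3$ we use the identity $\int_{\R^n}g(y)|y|^{2-n}dy=c_n\int\!\int_Vg(y)\,dy\,dV$, where $dV$ is the invariant probability measure on the two-dimensional subspaces. The restriction of $\langle Ay,y\rangle$ to $V$ again has eigenvalues in $[1/4,1]$. So $\cT_jf\lesssim\int\cT_j^Vf\,dV$, where $\cT_j^V$ is the planar operator acting on the planes parallel to $V$. Fubini's theorem and Minkowski's inequality finish the proof.
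\end{proof}

\subsection{Proof of the maximal estimates}
The kernel of $\cT_j$ is bounded by $C\delta^{-1}\chi_{S^\delta(0,A)}$ with $\delta=2^{-j-2}$. By the two propositions and the trivial $L^\infty$ bound, $\cT_j$ is of restricted weak type with norm $O(2^{\epsilon j})$ at every vertex of the relevant region. Taking geometric means, the same holds throughout the region. The Marcinkiewicz theorem then gives $\|\cT_j\|_{p\to q}\lesssim2^{\epsilon j}$ at all interior points.

Every interior point lies on an open segment joining $(1/p_*,1/p_*)$ to another interior point. Interpolating with Lemma \ref{lem-decay} and taking $\epsilon$ small, we get $\|\cT_j\|_{p\to q}\lesssim2^{-cj}$ there for some $c>0$. The estimates for $\fM_n$ now follow from \eqref{sum}. For $M$ we restrict the supremum in $\cT_j$ to diagonal matrices and use \eqref{axis}. \qed

\section{Proof of Proposition \ref{prop-plane}}\label{sec-plane}

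\subsection{Families of plane curves}
Let $I$ be a compact interval. For a function $g$ on $I$, let $g^\delta$ be the $\delta$-neighborhood of its graph.

\begin{thm}[{Zahl \cite[Section 1.4]{Z}}]\label{zahl}
Let $k\ge1$ and let $\mathcal F$ be a bounded subset of $C^\infty(I)$ such that
\begin{equation}\label{forbid}
\inf_{y\in I}\sum_{i=0}^k|g^{(i)}(y)-\tilde g^{(i)}(y)|\gtrsim\|g-\tilde g\|_{C^k(I)},\qquad g,\tilde g\in\mathcal F.
\end{equation}
Let $\epsilon>0$ and let $\delta$ be sufficiently small. If $\mathcal G\subset\mathcal F$ has at most $r/\delta$ elements in each $C^k$-ball of radius $r\ge\delta$, then
\[ \Big\|\sum_{g\in\mathcal G}\chi_{g^\delta}\Big\|_{\frac{k+1}k}\le\delta^{-\epsilon}(\delta\#\mathcal G)^{\frac k{k+1}}. \]
\end{thm}

\begin{defn}
Let $\Theta\subset\R^m$ be compact and let $g_\vartheta(y)$ be smooth near $I\times\Theta$. We call this family \emph{$k$-determined} if
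\[ \vartheta=\Psi\big(y,g_\vartheta(y),\dots,g^{(k)}_\vartheta(y)\big),\qquad (y,\vartheta)\in I\times\Theta, \]
for a map $\Psi$ which is smooth near the compact set of these jets.
\end{defn}

\begin{lem}\label{lem-curves}
Let $g_\vartheta$ be $k$-determined and $0<\delta\lesssim1$. Let $U\subset\R$ be measurable. Suppose that for each $s\in U$ there is $\vartheta_s\in\Theta$ with
\[ |F\cap g_{\vartheta_s}^\delta|\ge\mu\delta,\qquad\text{and that}\qquad|s-s'|\lesssim|\vartheta_s-\vartheta_{s'}|\quad(s,s'\in U). \]
Then $\mu^{k+1}|U|\lessapprox|F|$.
\end{lem}

\begin{proof}
We have $|U|\lesssim1$, so the claim is trivial if $\delta\sim1$. A function which is smooth near a compact set is Lipschitz on it. Hence, for every $y\in I$,
\[ \|g_\vartheta-g_{\tilde\vartheta}\|_{C^k}\lesssim|\vartheta-\tilde\vartheta|\lesssim\sum_{i=0}^k|g_\vartheta^{(i)}(y)-g_{\tilde\vartheta}^{(i)}(y)|, \]
which gives \eqref{forbid}. Let $U'$ be a maximal $C\delta$-separated subset of $U$. If $C$ is large, $\mathcal G=\{g_{\vartheta_s}:s\in U'\}$ satisfies the ball condition. By H\"older's inequality and Theorem \ref{zahl},
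\[ \mu\delta\#U'\le\int_F\sum_{g\in\mathcal G}\chi_{g^\delta}\lessapprox|F|^{\frac1{k+1}}(\delta\#U')^{\frac k{k+1}}. \]
Since $|U|\lesssim\delta\#U'$, the lemma follows.
\end{proof}

For $Z\subset\R^2$ we write $\pi Z$ for its projection to the second coordinate, and $Z^{x_2}=\{x_1:(x_1,x_2)\in Z\}$. Then
\begin{equation}\label{fub}
|Z|\le|\pi Z|\,\sup_{x_2}|Z^{x_2}|.
\end{equation}

\subsection{Proof of \eqref{rot}}
Let $I=[-1/2,1/2]$. The shells with centers $|x|\le1/10$ are covered by finitely many rotations of $R=I\times(0,\infty)$, and $\cK$ is rotation invariant. It is therefore enough to estimate the set $Z$ of $x$, $|x|\le1/10$, such that $|F\cap R\cap S^\delta(x,A)|\ge c\mu\delta$ for some $A\in\cK$.

The set $R\cap S^\delta(x,A)$ lies in the $C\delta$-neighborhood of the graph of
\[ g(y)=x_2+\beta w+h,\qquad w=y-x_1,\quad h=\sqrt{\tau-bw^2},\quad y\in I, \]
where $\beta=-A_{12}/A_{22}$, $\tau=1/A_{22}$, and $b=\det A/A_{22}^2$. The ellipse encloses the unit disc centered at $x$, and $|w|\le3/5$. Hence $h\ge4/5$ and $g-x_2\ge4/5$. Differentiation gives
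\[ g'=\beta-\frac{bw}h,\qquad g''=-\frac{b\tau}{h^3},\qquad g'''=-\frac{3b^2\tau w}{h^5}. \]

First, the family with parameters $(x_1,x_2,\beta,\tau,b)$ is $4$-determined. Indeed,
\[ P:=(-g'')^{-2/3}=c_0-c_1w^2,\qquad c_0=\tau^{1/3}b^{-2/3},\quad c_1=b^{1/3}\tau^{-2/3}. \]
The $4$-jet of $g$ gives $P,P',P''$, and from them $c_1=-P''/2$, $w=P'/P''$, and $c_0=P+c_1w^2$. Then $b=(c_0^2c_1)^{-1}$ and $\tau=(c_0c_1^2)^{-1}$, while $\beta$ and $x_2$ are read off from $g'$ and $g$. Choose one ellipse for each $x_2\in\pi Z$. Lemma \ref{lem-curves} yields
\begin{equation}\label{r1}
\mu^5|\pi Z|\lessapprox|F|.
\end{equation}

Second, the subfamily with $x_2=0$ is $3$-determined. To see this put $\phi=g'''/(3g'')=bw/h^2$ and $\gamma=b/h^2$. A computation gives
\[ \phi g'-g''=\gamma g,\qquad g-wg'=h(1+\gamma w^2). \]
Since $g\ge4/5$, the $3$-jet smoothly determines $\gamma$, then $w=\phi/\gamma$ and $h$, and finally $b=\gamma h^2$, $\tau=h^2+bw^2$, and $\beta=g'+bw/h$. After a vertical translation, Lemma \ref{lem-curves} gives
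\begin{equation}\label{r2}
\mu^4|Z^{x_2}|\lessapprox|F|
\end{equation}
uniformly in $x_2$. By \eqref{fub}, the first estimate in \eqref{rot} follows from \eqref{r2}, and the second from the product of \eqref{r1} and \eqref{r2}.

\subsection{Proof of \eqref{axis}}
Write $A=\operatorname{diag}(t_1^{-2},t_2^{-2})$ with $t_1,t_2\in[1,2]$. By reflections and an exchange of coordinates, we need only consider the part of the shell where
\[ 0\le y_1-x_1\le\tfrac34t_1,\qquad y_2>x_2. \]
On this part $1/2\le y_2-x_2\le3$. We split it into the piece $y_1-x_1\le\delta^{1/2}$ and the pieces
\[ \rho\le y_1-x_1\le1.1\rho,\qquad \rho=(1.1)^l\delta^{1/2}\le\tfrac34t_1,\quad l\ge0. \]
For the first piece we put $\rho=\delta^{1/2}$. There are $O(\log(1/\delta))$ pieces. So it suffices to treat one of them, with $\mu$ replaced by $\mu_1\sim\mu/\log(1/\delta)$.

Tile the plane by closed rectangles $B$ of dimensions $\frac\rho{10}\times\rho^2$. Let $Z_B$ be the set of $x$ for which there is an ellipse centered at $x$, with vertex $(x_1,x_2+t_2)\in B$, such that the chosen piece of its shell meets $F$ in measure at least $\mu_1\delta$. This piece is contained in a fixed dilate $B^*$ of $B$. Put $F_B=F\cap B^*$. As the $B^*$ have bounded overlap, it is enough to prove
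\begin{equation}\label{box}
\mu_1^3|Z_B|\lessapprox|F_B|,\qquad\mu_1^7|Z_B|\lessapprox|F_B|^2.
\end{equation}
We may assume that $Z_B$ is nonempty. For the first piece, \eqref{box} is immediate from $\mu_1\lesssim\rho$, $|Z_B|\lesssim\rho$, and $\mu_1\rho^2\le|F_B|$.

Now consider any other piece. Translate so that $B=[0,\rho/10]\times[0,\rho^2]$, and write the vertex as $(\rho\xi,\rho^2\zeta)$. Set $y_1=\rho u$. Then $u\in I=[1,1.2]$ and $W:=u-\xi\in[0.9,1.2]$.

\smallskip
\noindent{\it The slices.} Fix $x_2\in\pi Z_B$ and introduce $v$ by
\[ (y_2-x_2)^2=x_2^2+\rho^2v. \]
In the variables $(u,v)$ the ellipse is the parabola
\[ v=\zeta'-b(u-\xi)^2,\qquad b=(t_2/t_1)^2\in[\tfrac14,4],\quad\zeta'=\zeta(t_2-x_2)=O(1). \]
These parabolas belong to a fixed $2$-determined family with parameters $(\xi,\zeta',b)$. The piece of the shell is mapped into the $\delta'$-neighborhood of the parabola, where $\delta'=C\delta/\rho^2$. The Jacobian is $\sim\rho^{-3}$ on $1/2\le y_2-x_2\le3$. Thus the image of this part of $F_B$ has measure $\lesssim\rho^{-3}|F_B|$, and it meets each of these neighborhoods in measure $\gtrsim(\mu_1/\rho)\delta'$. Lemma \ref{lem-curves} with $U=\rho^{-1}Z_B^{x_2}$ gives
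\begin{equation}\label{a1}
\mu_1^3|Z_B^{x_2}|\lessapprox\rho\,|F_B|.
\end{equation}

\noindent{\it The projection.} This time set $y_2=\rho^2v$. The arc becomes the graph of
\[ G(u)=\zeta-\frac{aW^2}{1+\sqrt H},\qquad H=1-a\gamma W^2,\quad a=\frac{t_2}{t_1^2},\quad\gamma=\frac{\rho^2}{t_2}. \]
The parameters $(\xi,\zeta,a,\gamma)$ lie in the compact set
\[ 0\le\xi\le\tfrac1{10},\quad0\le\zeta\le1,\quad\tfrac14\le a\le2,\quad0\le a\gamma\le\tfrac9{16}, \]
which does not depend on $\rho$. On it $H\ge0.19$. We have
\[ G'=-aWH^{-1/2},\qquad G''=-aH^{-3/2},\qquad G'''=-3a^2\gamma WH^{-5/2}. \]
Consequently
\[ H=1-\frac{G'G'''}{3(G'')^2},\qquad W=\frac{G'}{G''H},\qquad a=-G''H^{3/2},\qquad\gamma=\frac{1-H}{aW^2}, \]
and $\zeta$ is recovered from $G$. Because $W\ge0.9$, the family is $3$-determined. Since $x_2=\rho^2\zeta-t_2$ and $\gamma=\rho^2/t_2$, any two of our ellipses satisfy
\[ \rho^2|x_2-\tilde x_2|\lesssim|\zeta-\tilde\zeta|+|\gamma-\tilde\gamma|. \]
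So Lemma \ref{lem-curves} applies with $U=\rho^2\pi Z_B$, again at the scale $\delta'$. It gives $(\mu_1/\rho)^4\rho^2|\pi Z_B|\lessapprox\rho^{-3}|F_B|$, that is,
\begin{equation}\label{a2}
\mu_1^4|\pi Z_B|\lessapprox\rho^{-1}|F_B|.
\end{equation}

As $|\pi Z_B|\lesssim1$, the first estimate in \eqref{box} follows from \eqref{fub} and \eqref{a1}. The second follows from \eqref{fub} and the product of \eqref{a1} and \eqref{a2}, in which $\rho$ cancels. \qed

\section{Proof of Proposition \ref{prop-high}}\label{sec-high}
Throughout this section $n\ge4$, and $E$ is replaced by its part in $|x|\le1/10$. Let $X$ be a maximal $\delta$-separated subset of $E$, and let $\nu$ be $\delta^n$ times the counting measure on $X$. Then
\[ |E|\lesssim m:=\nu(X)\lesssim1. \]
Moreover $\nu(T)\lesssim|T|$ for every ball or tube $T$ of width at least $\delta$. For $x\in X$ choose $A_x\in\cK$ so that $S_x=S^\delta(x,A_x)$ satisfies $|F\cap S_x|\ge\mu\delta$. Put $L=\log(1/\delta)$.

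\subsection{Pencils of quadrics}
We write $B[Y]=\langle BY,Y\rangle$ for a symmetric matrix $B$, and $s_1(B)\ge s_2(B)\ge\cdots$ for its singular values. Recall that $s_{i+j-1}(B+B')\le s_i(B)+s_j(B')$. Let $Q_x$ be the symmetric matrix of size $n+1$ with
\[ Q_x[(y,1)]=\langle A_x(y-x),y-x\rangle-1. \]
All its singular values are $\sim1$. The first $n$ components of $Q_x(y,1)$ form the vector $A_x(y-x)$.

For $z,x\in X$ fix $u=u(z,x)\in\R$ minimizing $s_2(Q_x-uQ_z)$, and set
\[ B=Q_x-uQ_z,\qquad d=s_1(B),\qquad\Delta=s_2(B). \]
For any $v\in\R$ we have $|u-v|\lesssim s_3((u-v)Q_z)\le2s_2(Q_x-vQ_z)$. It follows that $|u|\lesssim1$ and
\begin{equation}\label{pencil}
s_1(Q_x-vQ_z)\gtrsim d,\qquad s_2(Q_x-vQ_z)\ge\Delta\qquad(v\in\R).
\end{equation}
Applying $B$ to $(z,1)$ shows that $|x-z|\lesssim d$.

For $D,\eta\in\{2^i\delta:i\ge0\}$ let
\[ N(z)=N_{D,\eta}(z)=\{x\in X:\ D\le d+\delta<2D,\ \ \eta\le\Delta+\delta<2\eta\}. \]
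Only $\eta\le D\lesssim1$ occurs, so there are $J\lesssim L^2$ classes. Put $\kappa=\eta/D$.

\begin{lem}\label{lem-vol}
If $x\in N(z)$, then $|S_z\cap S_x|\lesssim L^2\delta^2D^{-1}\kappa^{-1/2}$.
\end{lem}

\begin{proof}
Take $\phi\ge\chi_{[-1,1]}$ with $\widehat\phi$ bounded and compactly supported. Considering the points $Y=r(y,1)$, $1/2\le r\le1$, we see that
\[ |S_z\cap S_x|\lesssim\int_{\R^{n+1}}e^{-|Y|^2}\phi(Q_z[Y]/\delta)\,\phi(Q_x[Y]/\delta)\,dY. \]
By Fourier inversion and the formula for Gaussian integrals, this is
\[ \lesssim\delta^2\iint_{|\alpha|,|\beta|\lesssim1/\delta}\ \prod_{j=1}^{n+1}\big(1+s_j(\alpha Q_z+\beta Q_x)\big)^{-1/2}d\alpha\,d\beta. \]
Where $|\alpha|\ge C|\beta|$ with $C$ large, all the singular values are $\gtrsim|\alpha|$. Since $n+1\ge5$, this region contributes $O(1)$ to the integral.

Elsewhere put $\alpha=-v\beta$, $|v|\le C$, so that $d\alpha=|\beta|dv$. By \eqref{pencil} and $|\beta|\lesssim1/\delta$, the product of the first two factors is $\lesssim|\beta|^{-1}(D\eta)^{-1/2}$. Let $\Lambda$ be the set of eigenvalues of $A_z^{-1/2}A_xA_z^{-1/2}$. The matrix $A_x-vA_z$ is an $n\times n$ submatrix of $Q_x-vQ_z$, and $n\ge4$. Therefore
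\[ s_3(Q_x-vQ_z)\ge s_4(Q_x-vQ_z)\ge s_n(A_x-vA_z)\gtrsim\dist(v,\Lambda). \]
Bounding the remaining factors by $1$, we find that this region contributes
\[ \lesssim(D\eta)^{-1/2}\int_{|\beta|\lesssim1/\delta}\int_{|v|\le C}\frac{dv\,d\beta}{1+|\beta|\dist(v,\Lambda)}\lesssim L^2(D\eta)^{-1/2}.\qedhere \]
\end{proof}

\subsection{Nearly singular pairs}
In this subsection $\kappa\le c_0$ for a small constant $c_0$. If $x\in N(z)$, the spectral theorem gives a unit vector $\ell=\ell(z,x)\in\R^{n+1}$ such that
\begin{equation}\label{rank1}
Q_x-uQ_z=a\,\ell\ell^T+O(\eta),\qquad|a|\sim D,\quad|u|\sim1.
\end{equation}
The lower bound for $|u|$ holds because $1\lesssim s_2(Q_x)\le\Delta+C|u|$. For unit vectors we write $\angle(\ell,\tilde\ell)=\min_\pm|\ell\pm\tilde\ell|$.

\begin{lem}\label{lem-near}
Let $\ell_0$ be a unit vector and $\kappa\le\theta\lesssim1$. Consider the pairs $(z,x)$ with $x\in N(z)$ and $\angle(\ell(z,x),\ell_0)\le\theta$.

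{\rm(i)} If one of $z,x$ is fixed, the other lies in a set of $\nu$-measure $\lesssim D^n\theta^{n-1}$.

{\rm(ii)} If $z$ is fixed and $\theta\ge\kappa^{1/2}$, the union of the sets $S_z\cap S_x$ has measure $\lesssim\theta\delta$.
\end{lem}

\begin{proof}
Let $\ell_0'$ consist of the first $n$ components of $\ell_0$. Applying \eqref{rank1} to $(z,1)$ and to $(x,1)$, we obtain
\[ z-x=tA_x^{-1}\ell_0'+O(D\theta),\qquad x-z=t'A_z^{-1}\ell_0'+O(D\theta) \]
with $|t|,|t'|\lesssim D$. So the free point lies in a tube of length $O(D)$ and width $O(D\theta)$. Since $D\theta\ge\delta$, this proves (i).

If $y\in S_z\cap S_x$, then \eqref{rank1} gives $D|\ell\cdot(y,1)|^2\lesssim\eta$. Hence $|\ell_0\cdot(y,1)|\lesssim\theta$. On a sphere of dimension at least two, an affine function with coefficient vector of size $\sim1$ is $O(\theta)$ only on a set of measure $O(\theta)$. An affine change of variables gives (ii).
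\end{proof}

\begin{lem}\label{lem-common}
Fix $x_1,x_2\in X$ and $\kappa^{1/2}\le\theta\lesssim1$. Let $Z_\theta$ be the set of $z\in X$ such that $x_1,x_2\in N(z)$ and $\theta\le\angle(\ell(z,x_1),\ell(z,x_2))\le2\theta$. Then
\[ \nu(Z_\theta)\lesssim D^n\kappa^{n-2}\theta^{3-n}. \]
\end{lem}

\begin{proof}
For $z\in Z_\theta$ write $\ell_i=\ell(z,x_i)$. Eliminating $Q_z$ from \eqref{rank1}, we get
\[ Q_{x_1}-wQ_{x_2}=R+O(\eta),\qquad R=a\,\ell_1\ell_1^T+b\,\ell_2\ell_2^T,\quad|a|\sim|b|\sim D, \]
for some $w\in\R$. Fix one point $\tilde z\in Z_\theta$ and mark its data with tildes. Then $(\tilde w-w)Q_{x_2}$ is within $O(\eta)$ of $R-\tilde R$, which has rank at most $4<n+1$. Thus $|w-\tilde w|\lesssim\eta$, and
\begin{equation}\label{RR}
R=\tilde R+O(\eta).
\end{equation}

Let $V$ be the plane spanned by $\tilde\ell_1,\tilde\ell_2$. For a unit vector $e\perp V$, \eqref{RR} gives $|Re|\lesssim\eta$. Taking the component of $Re$ orthogonal to $\ell_2$, we get $D\theta|\ell_1\cdot e|\lesssim\eta$. Hence
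\begin{equation}\label{nearV}
\dist(\ell_1,V)\lesssim\kappa/\theta.
\end{equation}

Next let $e\in V$ be a unit vector orthogonal to $\ell_1$. Then $|R[e]|=|b|(\ell_2\cdot e)^2\lesssim D\theta^2$. Since $\eta\le D\theta^2$, \eqref{RR} gives $|\tilde R[e]|\lesssim D\theta^2$. If $\tilde a$ and $\tilde b$ have the same sign, it follows that $|\tilde\ell_1\cdot e|\lesssim\theta$. Otherwise put
\[ v_\pm=D^{-1/2}\big(|\tilde a|^{1/2}\tilde\ell_1\pm|\tilde b|^{1/2}\tilde\ell_2\big),\qquad\hat v_\pm=v_\pm/|v_\pm|. \]
Then $|v_+\cdot e|\,|v_-\cdot e|\lesssim\theta^2$ and $|v_+\wedge v_-|\sim\theta$. In the plane $V$ we have $|\hat v_+\wedge\hat v_-|\le2\max_\pm|\hat v_\pm\cdot e|$. Therefore
\[ |v_+\wedge v_-|\,\min_\pm|\hat v_\pm\cdot e|\le2|v_+\cdot e|\,|v_-\cdot e|, \]
and so $\min_\pm|\hat v_\pm\cdot e|\lesssim\theta$.

In both cases the projection of $\ell_1$ to $V$ makes an angle $O(\theta)$ with one of at most two lines that are independent of $z$. Together with \eqref{nearV}, this places $\ell_1$ in one of $O(\theta^2/\kappa)$ fixed balls of radius $O(\kappa/\theta)$. Lemma \ref{lem-near}(i), with $x=x_1$ fixed, gives $\nu(Z_\theta)\lesssim(\theta^2/\kappa)D^n(\kappa/\theta)^{n-1}$.
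\end{proof}

\subsection{Completion of the proof}
Choose $Y_x\subset F\cap S_x$ with $|Y_x|=\mu\delta$, and let $\Phi(y)=\nu(\{x:y\in Y_x\})$. Then $\int_F\Phi=\mu\delta m$. At least half of this integral comes from the set where
\[ \Phi\ge\lambda:=\frac{\mu\delta m}{2|F|}. \]
For each class $(D,\eta)$ and each $z\in X$ define
\[ W_z=\big\{y\in Y_z:\ \nu(\{x\in N(z):y\in S_x\})\ge\lambda/J\big\}. \]
As the class varies, these sets cover $Y_z\cap\{\Phi\ge\lambda\}$. Thus $\int|W_z|\,d\nu(z)\ge\mu\delta m/(2J)$ for some class, which we now fix. Put $\mu_1=\mu/(4J)$ and $X_1=\{z:|W_z|\ge\mu_1\delta\}$. Since $|W_z|\le\mu\delta$, we have $\nu(X_1)\ge m/(4J)$.

Let $z\in X_1$ and let $W\subset W_z$ have measure at least $\mu_1\delta/2$. Then $\int_{N(z)}|S_x\cap W|\,d\nu(x)\ge\lambda\mu_1\delta/(2J)$. So Lemma \ref{lem-vol} gives
\begin{equation}\label{degree}
\nu(\{x\in N(z):S_x\cap W\ne\emptyset\})\ge\varrho D^n,\qquad\varrho:=\frac{c\,\mu^2m\,\kappa^{1/2}}{J^2L^2D^{n-1}|F|},
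\end{equation}
for a constant $c>0$. Because $N(z)$ lies in a ball of radius $O(D)$,
\begin{equation}\label{trivial}
\varrho\lesssim m_D:=\min(1,mD^{-n}).
\end{equation}

Set $\theta_*=\max(\kappa^{1/2},\mu_1,\varrho^{1/(n-1)})$, so that $\theta_*\lesssim1$. We claim that
\begin{equation}\label{key}
\varrho^2\theta_*\lesssim J\,m_D\,\kappa^{n/2}.
\end{equation}
Let $c_1$ be a small constant and $\theta_0=c_1\theta_*$. If $\kappa^{1/2}\ge\theta_0$, then $\theta_*\lesssim\kappa^{1/2}$ and $\varrho\lesssim\kappa^{(n-1)/2}$. In this case \eqref{key} follows from \eqref{trivial}.

Suppose that $\kappa^{1/2}<\theta_0$. Then $\kappa\le c_0$ if $c_1$ is small enough. For every $z\in X_1$ and every unit vector $\ell_0$ we have
\begin{equation}\label{far}
\nu(\{x\in N(z):\angle(\ell(z,x),\ell_0)>\theta_0\})\ge\varrho D^n/2.
\end{equation}
Indeed, if $\theta_*=\varrho^{1/(n-1)}$, this follows from \eqref{degree} with $W=W_z$ and Lemma \ref{lem-near}(i). If $\theta_*=\mu_1$, remove from $W_z$ the union in Lemma \ref{lem-near}(ii). It has measure at most $\mu_1\delta/2$, and we apply \eqref{degree} to what remains.

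Now consider the triples $(z,x_1,x_2)$ with $z\in X_1$, $x_1,x_2\in N(z)$, and $\angle(\ell(z,x_1),\ell(z,x_2))>\theta_0$. By \eqref{degree} and \eqref{far}, their $\nu^3$-measure is $\gtrsim J^{-1}m\varrho^2D^{2n}$. On the other hand $|x_1-x_2|\lesssim D$, so the pairs $(x_1,x_2)$ have measure $\lesssim m\,m_DD^n$. For each pair we sum Lemma \ref{lem-common} over $\theta=2^i\theta_0$, $i\ge0$. The sum is geometric since $n\ge4$, and the admissible $z$ have measure $\lesssim D^n\kappa^{n-2}\theta_*^{3-n}$. Comparing the two bounds,
\[ \varrho^2\lesssim J\,m_D\,\kappa^{n-2}\theta_*^{3-n}\le J\,m_D\,\kappa^{n/2}\theta_*^{-1}. \]
The last step uses $\kappa\le\theta_*^2$ and $n\ge4$. This proves \eqref{key}.

We use \eqref{key} first with $\theta_*\ge\kappa^{1/2}$ and then with $\theta_*\ge\mu_1$. Combined with \eqref{trivial}, it yields
\[ \varrho^{n-1}\lessapprox m_D^{n-2}\kappa^{(n-1)/2},\qquad\varrho^n\lessapprox\mu^{-1}m_D^{n-1}\kappa^{n/2}. \]
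When we insert the value of $\varrho$ from \eqref{degree}, the powers of $\kappa$ cancel. Since $m_D\le mD^{-n}$, we obtain
\[ \Big(\frac{\mu^2m}{|F|}\Big)^{n-1}\lessapprox D\,m^{n-2},\qquad\Big(\frac{\mu^2m}{|F|}\Big)^n\lessapprox\mu^{-1}m^{n-1}. \]
As $D\lesssim1$ and $|E|\lesssim m$, these are the second and third estimates of Proposition \ref{prop-high}. The first follows from the second because $|E|\lesssim1$. \qed

\end{document}
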